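\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title[Sendov's and Borcea's conjectures for normal matrices]
{Sendov's and Borcea's conjectures hold for normal matrices of large order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sendov's conjecture, proved in 2026, and Borcea's variance conjectures
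compare the spectrum of a circulant matrix with the spectra of its
principal submatrices. We show that in large order they hold for every
normal matrix. If \(A\) is normal of sufficiently large order \(n\), then
each eigenvalue of \(A\) lies within distance
\[
\min_{c\in\C}\frac1n\sum_{k=1}^n|\lambda_k(A)-c|
\]
of an eigenvalue of a principal submatrix of order \(n-1\). The constant
and the exponent are optimal. There are exactly two families of extremal
matrices, one of which is parametrized by the complex Hadamard matrices.
With the standard deviation of the spectrum as the radius, the conclusion
holds for every \(n\ge10^4\). In particular, Sendov's theorem extends to
all normal contractions of these orders.
\end{abstract}

\maketitle

\section{Introduction}

For \(\lambda_1,\dots,\lambda_n\in\C\) and \(0<r<\infty\), put
\[
\sigma_r=\min_{c\in\C}\Bigl(\frac1n\sum_{k=1}^n|\lambda_k-c|^r\Bigr)^{1/r},
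\qquad
\sigma_\infty=\min_{c\in\C}\max_k|\lambda_k-c|.
\]
These numbers are nondecreasing in \(r\). We write \(\sigma_r(f)\) when
the \(\lambda_k\) are the zeros of a polynomial \(f\), and
\(\sigma_r(A)\) when they are the eigenvalues of a matrix \(A\).

The case \(r=\infty\) of the following statement was proposed by Sendov
in 1958. The finite exponents are due to Borcea; see~\cite{KPPSS11}.

\begin{conj}[Sendov, Borcea]\label{conj}
Let \(1\le r\le\infty\). Every zero of a polynomial \(f\) of degree
\(n\ge2\) is within distance \(\sigma_r(f)\) of a critical point of \(f\).
\end{conj}

The following developments are the ones closest to this paper.

\begin{itemize}
\item Around 2003, Komarova and Rivin~\cite{KR03}, Pereira~\cite{Per03}
and Malamud~\cite{Mal05} realized critical points as eigenvalues of
compressions of normal matrices. Borcea~\cite{Bor03} placed Sendov's
conjecture within the wider problem of comparing the spectrum of a normal
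matrix with the spectra of its principal submatrices.

\item In 2011, Khavinson, Pereira, Putinar, Saff and
Shimorin~\cite{KPPSS11} studied the variance conjectures together with
their matrix formulations, and proved Conjecture~\ref{conj} for cubics.

\item In 2022, Tao~\cite{Tao22} proved the case \(r=\infty\) in all
sufficiently large degrees. In 2026, Zhang~\cite{Zha26a} showed that
\(n\ge10^{200000}\) is sufficient.

\item In August 2026, Mazur~\cite{Maz26} proved the case \(r=\infty\) in
every degree; see also Tao's account~\cite{Tao26}.

\item Shortly afterwards, Zhang~\cite{Zha26b} and Bouthat and
Fallat~\cite{BF26} gave computer-assisted proofs of the case \(r=2\), and
Zhang~\cite{Zha26c} proved Schmeisser's convex-hull version of the case
\(r=\infty\).
\end{itemize}

For an \(n\times n\) matrix \(A\), let \(A[l]\) be the submatrix obtained
by deleting row \(l\) and column \(l\). For an eigenvalue \(\lambda\) of
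\(A\), put
\[
\varrho(A,\lambda)=\min_{1\le l\le n}\dist\bigl(\lambda,\spec A[l]\bigr).
\]
Every monic polynomial \(f\) is the characteristic polynomial of a
circulant \(A\), and each \(A[l]\) then has characteristic polynomial
\(f'/n\). Thus Conjecture~\ref{conj}, and all the cases of it listed
above, belong to the circulant case of the following question.

\begin{prob}\label{prob}
Is \(\varrho(A,\lambda)\le\sigma_r(A)\) for every eigenvalue \(\lambda\)
of every normal matrix \(A\)?
\end{prob}

A positive answer is a substitute for Cauchy interlacing in a setting
where the submatrices need not be normal. It is not a formal consequence
of the polynomial case. The characteristic polynomials of the \(A[l]\)
add up to \(f'\), but a sum of polynomials can vanish in a disk in which
no summand does.

We answer Problem~\ref{prob} in large order, for all \(r\ge1\) at once.

\begin{thm}\label{thm:main}
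There is an absolute constant \(n_0\) such that
\[
\varrho(A,\lambda)\le\sigma_1(A)
\]
for every normal matrix \(A\) of order \(n\ge n_0\) and every eigenvalue
\(\lambda\) of \(A\). Equality holds if and only if
\(A=cI_n+(\lambda-c)A_0\) for some \(c\in\C\), where either
\begin{enumerate}
\item[(i)] \(A_0=U\diag(1,\omega,\dots,\omega^{n-1})U^*\), with
\(\omega=e^{2\pi i/n}\) and \(U\) a unitary matrix all of whose entries
have modulus \(n^{-1/2}\); or
\item[(ii)] \(A_0=vv^*\), with \(v\) a vector all of whose entries have
modulus \(n^{-1/2}\).
\end{enumerate}
\end{thm}

For \(r\ge2\) we obtain an explicit threshold.

\begin{thm}\label{thm:effective}
If \(A\) is normal of order \(n\ge10^4\), then
\(\varrho(A,\lambda)\le\sigma_2(A)\) for every eigenvalue \(\lambda\).
In particular, if \(\|A\|\le1\), then every eigenvalue of \(A\) is within
distance \(1\) of an eigenvalue of some \(A[l]\).
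\end{thm}

We do not compute \(n_0\), and we do not settle Problem~\ref{prob} below
these thresholds. In every order \(n\ge2\) we prove the weaker bound
\(\varrho(A,\lambda)\le\frac{2n}{n-1}\sigma_1(A)\); see
Proposition~\ref{prop:all}.

\begin{rem}
Family (ii) shows that \(\sigma_1\) cannot be replaced by \(\sigma_r\)
for any \(r<1\). It can also happen that only one of the \(n\)
submatrices has the required eigenvalue. This is the case for
\(\lambda=1\) when \(A\) is the direct sum of a cyclic permutation matrix
of order \(n-1\) and the \(1\times1\) zero matrix.
\end{rem}

\begin{rem}
The proofs use one submatrix at a time, together with the column sums in
\eqref{eq:cramer} below. They therefore give more. Let \((p_{lk})\) be
any doubly stochastic matrix and \(f=\prod_k(z-\lambda_k)\). For
\(n\ge n_0\), each zero of \(f\) is within \(\sigma_1(f)\) of a zero of
one of the \(n\) polynomials \(\sum_kp_{lk}f(z)/(z-\lambda_k)\).
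\end{rem}

\medskip
\noindent\textbf{Sketch of the proofs and new ideas.}
Normalize so that \(\sigma_1(A)=1\), the minimum is attained at \(c=0\),
and the eigenvalue is \(a\ge0\). Following Mazur~\cite{Maz26} and
Tao~\cite{Tao26}, we pass to reciprocal coordinates at \(a\) and
integrate from \(a\) to the origin. We do this for each of the \(n\)
characteristic polynomials \(Q_l\) of the submatrices.

The spectrum of \(A\) controls only the sum of these \(n\) integrals.
Lower bounds for their moduli, which suffice for polynomials, are
therefore of no use. Normality, however, forces all the numbers
\(Q_l(a)\) to have the same argument. It is thus enough to bound the
\emph{real part} of each normalized integral from below.

This real part can be much smaller than the modulus. We isolate it by
comparison with the Laplace transform of a real Gaussian, whose real part
is positive on the closed right half-plane. The ranges are as follows:
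\[
\begin{array}{ccl}
a\to0&:&\text{the Gaussian comparison and a balance condition
(Section~\ref{sec:origin})},\\
a\asymp1&:&\text{the Gaussian comparison and stability of (i)
(Section~\ref{sec:bounded})},\\
a\to\infty,\ a=o(n)&:&\text{the Gaussian comparison
(Section~\ref{sec:far})},\\
a\asymp n,\ a\le\frac n2+1&:&\text{positive definite functions
(Section~\ref{sec:far})},\\
a>\frac n2+1&:&\text{the argument principle
(Section~\ref{sec:assembly})}.
\end{array}
\]

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} reduces both theorems to an inequality for a
single submatrix. Section~\ref{sec:gauss} contains the Gaussian
comparison, and Sections~\ref{sec:origin}--\ref{sec:far} treat the first
four ranges. Theorem~\ref{thm:effective} is proved in
Section~\ref{sec:effective}, which depends only on
Section~\ref{sec:prelim}. The proof of Theorem~\ref{thm:main} is
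completed in Section~\ref{sec:assembly}. The arithmetic used in
Section~\ref{sec:effective} is listed in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

Let \(A=U\diag(\lambda_1,\dots,\lambda_n)U^*\) with \(U\) unitary, and
put \(m=n-1\). Let \(P\) and \(Q_l\) be the characteristic polynomials of
\(A\) and \(A[l]\). The matrix \(p_{lk}=|U_{lk}|^2\) is doubly
stochastic, so Cramer's rule gives
\begin{equation}\label{eq:cramer}
\frac{Q_l(z)}{P(z)}=\sum_{k=1}^n\frac{p_{lk}}{z-\lambda_k},
\qquad
\sum_{l=1}^nQ_l=P'.
\end{equation}
From now on we assume that
\begin{equation}\label{eq:H}
a:=\lambda_n\ge0,\qquad \varrho(A,a)\ge1.
\end{equation}
We write \(r_1\ge\dots\ge r_n\) for the moduli of the eigenvalues, and
\[
\Pi_0=\prod_{k<n}|\lambda_k|,\qquad \Pi=|\det A|=a\Pi_0.
\]

Fix an index \(l\). Let \(\zeta_1,\dots,\zeta_m\) be the eigenvalues of
\(A[l]\), let \(d=A_{ll}\), and let \(\E\) denote the average over
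\(1\le j\le m\). Put
\[
q_j=\frac1{a-\zeta_j},\qquad x_j=aq_j,\qquad
y_j=1-x_j=-\zeta_jq_j,\qquad \rho_j=|y_j|.
\]
By \eqref{eq:H}, we have \(|q_j|\le1\), \(\rho_j\le|\zeta_j|\) and
\(|\rho_j-1|\le a\). Define also
\[
\mu=\E\zeta,\qquad s=\E q,\qquad \nu=\E|q-s|^2\le1-|s|^2,\qquad
K=\prod_j|q_j|\le1,
\]
\[
F(t)=\prod_j(1-tx_j)=\frac{Q_l(a-at)}{Q_l(a)},\qquad
I=n\int_0^1F(t)\dd t.
\]
We write \(I_l\) and \(K_l\) when the index matters.

\begin{lem}\label{lem:average}
We have \(p_{ln}>0\) for every \(l\), \(|P'(a)|\ge n\), and
\begin{equation}\label{eq:average}
\frac1n\sum_{l=1}^n\frac{\Re I_l}{K_l}\le\Pi_0.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:cramer}, \(Q_l(a)=p_{ln}P'(a)\), and
\(|Q_l(a)|=1/K_l\ge1\). Hence \(p_{ln}>0\), and
\(Q_l(a)=e^{i\gamma}/K_l\) with \(\gamma\) independent of \(l\). Summing
gives \(|P'(a)|\ge n\). Moreover,
\[
\frac{e^{i\gamma}}n\sum_l\frac{I_l}{K_l}
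=\int_0^1P'(a-at)\dd t=\prod_{k<n}(-\lambda_k),
\]
which implies \eqref{eq:average}.
\end{proof}

The next lemma collects two classical facts.

\begin{lem}\label{lem:major}
\begin{enumerate}
\item[(i)] We have \(\sum_j\zeta_j+d=\sum_k\lambda_k\), and
\(\sum_j\varphi(\zeta_j)+\varphi(d)\le\sum_k\varphi(\lambda_k)\) for every
convex \(\varphi:\C\to\mathbb R\).
\item[(ii)] If \(\varphi:[0,\infty)\to[-\infty,\infty)\) is continuous
and nondecreasing and \(\varphi(e^t)\) is convex, then
\(\sum_j\varphi(|\zeta_j|)\le\sum_{k\le m}\varphi(r_k)\).
\end{enumerate}
\end{lem}

\begin{proof}
Triangularizing \(A[l]\) unitarily gives a matrix that is unitarily
similar to \(A\) and has diagonal \((\zeta_1,\dots,\zeta_m,d)\). This
diagonal is the image of \((\lambda_k)\) under a doubly stochastic
matrix, and (i) follows. Weyl's inequality~\cite{Wey49} bounds
\(\sum_j\varphi(|\zeta_j|)\) by the same sum over the singular values of
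\(A[l]\). The \(k\)-th of these is at most \(r_k\), which gives (ii).
\end{proof}

We shall use the following variant of the integration identities
in~\cite{Tao26,BF26}.

\begin{lem}\label{lem:identity}
Let \(\kappa>0\), and suppose that
\(\sum_{h\ne j,j'}(1-\rho_h)\ge\kappa\) whenever \(j\ne j'\). Then
\[
asI=1-(1-as)F(1)-R,\qquad |R|\le\frac{ma^2\nu}{\kappa^2}.
\]
\end{lem}

\begin{proof}
Since \(as=\E x\),
\begin{align*}
\frac{d}{dt}\bigl[(1-ast)F(t)\bigr]
&=-nasF(t)-F(t)\sum_j\frac{x_j-as}{1-tx_j}\\
&=-nasF(t)-\frac tm\sum_{j<j'}(x_j-x_{j'})^2\prod_{h\ne j,j'}(1-tx_h).
\end{align*}
On \([0,1]\) we have \(|1-tx_h|\le1-t+t\rho_h\le e^{-t(1-\rho_h)}\), so
each of the last products has modulus at most \(e^{-\kappa t}\).
Integrate, and use \(\sum_{j<j'}|x_j-x_{j'}|^2=m^2a^2\nu\).
\end{proof}

Lemma~\ref{lem:average} already gives a bound in every order.

\begin{prop}\label{prop:all}
If \(A\) is normal of order \(n\ge2\), then
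\(\varrho(A,\lambda)\le\frac{2n}{n-1}\sigma_1(A)\) for every eigenvalue
\(\lambda\).
\end{prop}

\begin{proof}
Otherwise, after an affine change of \(A\), \eqref{eq:H} holds and
\(\sum_k|\lambda_k|<m/2\). Then \(\Pi_0<2^{-m}\), and \(\E\rho<1/2\) for
every \(l\). Expanding \(F(t)=\prod_j(1-t+ty_j)\) and using the
arithmetic--geometric mean inequality, we get
\[
|F(t)-(1-t)^m|\le(1-t/2)^m-(1-t)^m.
\]
Thus \(|I-1|\le1-2^{-m}\) for every \(l\), contrary to
\eqref{eq:average}.
\end{proof}

\section{A Gaussian comparison}\label{sec:gauss}

In Sections~\ref{sec:gauss}--\ref{sec:far} we assume \eqref{eq:H} and
\begin{equation}\label{eq:norm}
\sum_k|\lambda_k|=\min_{c\in\C}\sum_k|\lambda_k-c|=n.
\end{equation}
Since zero is a subgradient at the minimum, there are numbers \(u_k\)
with
\begin{equation}\label{eq:fermat}
|u_k|\le1,\qquad \lambda_k=|\lambda_k|u_k,\qquad \sum_ku_k=0.
\end{equation}
These four sections are devoted to the following statement.

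\begin{prop}\label{prop:row}
Let \(n\) be sufficiently large and \(a\le n/2+1\). If an index \(l\)
satisfies
\begin{equation}\label{eq:bad}
\Re I\le K\Pi_0,
\end{equation}
then \(a=1\) and \(\zeta_1=\dots=\zeta_m=0\).
\end{prop}

We use four nonnegative quantities,
\begin{align*}
L&=n-\sum_j\rho_j,& D&=\sum_j(\rho_j-\Re y_j),\\
H&=\sum_j(|\zeta_j-a|-1),& V&=\sum_k\frac{(r_k-1)^2}{r_k+1}.
\end{align*}
We also put
\[
b=\sum_jx_j=B+i\beta,\qquad S=\sum_j|x_j|^2,\qquad
\tau=\frac1{100(1+a)},\qquad T=B+1+\tau S,
\]
where \(B\) and \(\beta\) are real.

\begin{lem}\label{lem:basic}
The following relations hold:
\begin{gather}
L\ge|d|+\sum_j\rho_j(|\zeta_j-a|-1),\label{eq:L}\\
B+1=L+D,\qquad S=\sum_j(\rho_j-1)^2+2D,\qquad
|\beta|\le\sum_j|\Im x_j|\le\sqrt{2nD},\label{eq:BD}\\
\frac{ma^2}{(a+2)^2}\le S\le ma^2,\qquad
T\le\min\{4n,\,1+2ma\},\label{eq:ST}\\
m|\mu|\le|d|+\sqrt{2nV},\qquad
m|s-a|\le2H+|d|+\sqrt{2nV},\label{eq:s}\\
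\Pi\le e^{-V/2},\qquad \Pi_0\le e^{1-a}.\label{eq:Pi}
\end{gather}
Moreover, for \(0\le t\le1\),
\begin{equation}\label{eq:decay}
|F(t)|\le\exp\Bigl(1-Lt-\sum_j\frac{t^2(\rho_j-1)^2}{2(1+t\rho_j)}\Bigr),
\qquad
|F(t)|\le\exp\Bigl(\frac{3-t^2V}2\Bigr).
\end{equation}
\end{lem}

\begin{proof}
Lemma~\ref{lem:major}(i) gives \(\sum_j|\zeta_j|+|d|\le n\). Since
\(|\zeta_j|=\rho_j|\zeta_j-a|\), this is \eqref{eq:L}. The identities in
\eqref{eq:BD} follow from \(x_j=1-y_j\). The inequality there follows
from Cauchy--Schwarz and
\begin{equation}\label{eq:im}
(\Im x_j)^2\le2\rho_j(\rho_j-\Re y_j).
\end{equation}
For \eqref{eq:ST}, use \(\E|q|^2\ge(\E|\zeta-a|)^{-2}\ge(a+2)^{-2}\),
together with \(T\le1+2\sum_j|x_j|\) and \(|x_j|\le\min\{a,1+\rho_j\}\).

By \eqref{eq:fermat} and Cauchy--Schwarz,
\[
\Bigl|\sum_k\lambda_k\Bigr|=\Bigl|\sum_k(|\lambda_k|-1)u_k\Bigr|
\le\sqrt{2nV}.
\]
Also
\(|a-\zeta_j-\overline{q_j}|=|q_j|^{-1}-|q_j|\le2(|\zeta_j-a|-1)\).
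These two bounds give \eqref{eq:s}.

Finally, for \(r\ge0\) and \(0\le t\le1\),
\[
\log(1-t+tr)\le t(r-1)-\frac{t^2(r-1)^2}{2(1+tr)}.
\]
Taking \(t=1\) and summing over the eigenvalues gives \eqref{eq:Pi}.
Summing over the \(\rho_j\) gives the first bound in \eqref{eq:decay}.
For the second, Lemma~\ref{lem:major}(ii) gives
\(|F(t)|\le\prod_{k\le m}(1-t+tr_k)\). Here
\(\sum_{k\le m}(r_k-1)\le1\), and the omitted modulus \(r_n\le1\)
contributes at most \(1\) to \(V\).
\end{proof}

We write \(X\ll Y\) or \(Y\gg X\) for \(X=O(Y)\), and \(c\) denotes a
positive constant that may vary. In the next lemma all constants are
absolute. It is important that the Gaussian has the real parameter \(S\),
and not \(\sum_jx_j^2\).

\begin{lem}\label{lem:gauss}
Suppose that \(S\ge1\) and \(\tau T\ge1\). Put \(\Lambda=|b|+\sqrt S\)
and \(G=\int_0^\infty e^{-bt-St^2/2}\dd t\). Then
\[
\Bigl|\int_0^\tau F(t)\dd t-G\Bigr|
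\ll\frac{\sqrt{DS/\tau}}{\Lambda^3}+\frac{S}{\tau\Lambda^4}
+\tau e^{-\tau T/5}.
\]
\end{lem}

\begin{proof}
By conjugation we may assume that \(\beta\ge0\). Let
\(g(t)=e^{-bt-St^2/2}\), and let \(t=ue^{-i\theta}\) with
\(0\le u\le\tau\) and \(0\le\theta\le\pi/8\). By \eqref{eq:im} and
\(\rho_j\le1+a\),
\[
\Bigl|\sum_jx_j^2-S\Bigr|\le2\sum_j|x_j||\Im x_j|\le2\sqrt{2(1+a)DS}.
\]
Since \(|tx_j|\le1/100\), expanding the logarithms gives
\(F(t)=g(t)e^{E(t)}\), where
\begin{equation}\label{eq:E}
|E(t)|\le\sqrt{2(1+a)DS}\,u^2+aSu^3.
\end{equation}
Now \(\sqrt{2(1+a)DS}\le S/8+4(1+a)D\) and \(D\le B+1\). Hence
\[
|E(t)|\le0.135\,Su^2+0.04\,(B+1)u.
\]
On the other hand,
\[
-\log|g(t)|\ge-1+0.9\,(B+1)u+\beta u\sin\theta+0.35\,Su^2.
\]
Consequently,
\begin{equation}\label{eq:majorant}
|g(t)|e^{|E(t)|}\le
\exp\bigl(1-\tfrac12(B+1)u-\beta u\sin\theta-\tfrac15Su^2\bigr).
\end{equation}

In \(\int_0^\tau(F-g)\), replace the segment by the ray
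\(\theta=\pi/8\) followed by the arc \(u=\tau\). On the ray, the right
side of \eqref{eq:majorant} is \(O(e^{-c\Lambda u})\), and
\(|F-g|\le|E||g|e^{|E|}\). By \eqref{eq:E}, this gives the first two
error terms. On the arc, both \(|F|\) and \(|g|\) are at most
\(e^{1-\tau T/5}\). Finally, \(t\le1+St^2/4\) for real \(t\), so
\(|g(t)|\le e^{1-Tt/4}\) for \(t\ge\tau\). Thus
\(\int_\tau^\infty|g|\ll\tau e^{-\tau T/5}\).
\end{proof}

We prove Proposition~\ref{prop:row} by contradiction along a sequence, in
the manner of~\cite{Tao22}. Until the end of Section~\ref{sec:far}, we
consider a sequence of matrices and indices, with \(n\to\infty\), that
satisfy the hypotheses of the proposition but not its conclusion. We pass
to subsequences freely. Implied constants may depend on the sequence, but
not on \(n\).

\begin{lem}\label{lem:positive}
Suppose that
\[
S\to\infty,\qquad \tau T\to\infty,\qquad \beta^2\ll(B+2)T,\qquad
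\int_\tau^1|F(t)|\dd t=o(1/T).
\]
Then \(\Re I\ge cn/T\) along a subsequence.
\end{lem}

\begin{proof}
Let \(\Phi(z)=\int_0^\infty e^{-zv-v^2/2}\dd v\), so that
\(G=S^{-1/2}\Phi(b/\sqrt S)\). For \(\Re z>0\), the Fourier
representation of the Gaussian and Jensen's inequality give
\begin{equation}\label{eq:voigt}
\Re\Phi(z)=\frac1{\sqrt{2\pi}}\int_{\mathbb R}
\frac{\Re z}{|z+i\xi|^2}\,e^{-\xi^2/2}\dd\xi\ge\frac{\Re z}{|z|^2+1}.
\end{equation}
For \(\Re z=0\) we have \(\Re\Phi(z)=\sqrt{\pi/2}\,e^{-|z|^2/2}>0\).
The last error term in Lemma~\ref{lem:gauss} is \(o(1/T)\), because
\(\tau T\to\infty\). It remains to compare \(\Re G\) with \(1/T\) and
with the first two error terms.

Suppose first that \(|b|\ll\sqrt S\). Then \(T\ll\sqrt S+\tau S\), so
\(\tau\sqrt S\to\infty\). Since \(T\ge\tau S\), also \(\sqrt S=o(T)\).
The points \(b/\sqrt S\) are bounded and have real part at least
\(-S^{-1/2}\). By continuity, \(\Re G\ge cS^{-1/2}\ge c/T\). Since
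\(D\le B+1\ll\sqrt S\), the first two error terms are
\[
O\bigl(S^{-1/2}(\tau\sqrt S)^{-1/2}\bigr)=o(S^{-1/2}).
\]

Suppose next that \(|b|/\sqrt S\to\infty\). We claim that
\(\tau B\to\infty\). Otherwise \(B+2\ll1/\tau\) along a subsequence.
Then \(T\ll\tau S\), and
\[
|b|^2\ll\tau^{-2}+T/\tau\ll T/\tau\ll S,
\]
a contradiction. It follows that \(D\ll B\) and \(|b|^2\ll BT\). By
\eqref{eq:voigt},
\[
\Re G\ge\frac B{|b|^2+S}\ge\frac B{2|b|^2}\ge\frac cT.
\]
The first two error terms, divided by \(B/|b|^2\), are
\[
O\Bigl(\frac{\sqrt S}{|b|\sqrt{\tau B}}+\frac S{|b|^2\tau B}\Bigr)=o(1).
\qedhere
\]
\end{proof}

\section{The argument near the origin}\label{sec:origin}

When \(a\to0\), the bound \(\beta^2\le2nD\) is too weak for
Lemma~\ref{lem:positive}. We improve it by transferring the balance
condition \eqref{eq:fermat} from \(A\) to \(A[l]\). We shall use twice
the elementary inequality
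\begin{equation}\label{eq:taylor}
|\lambda_k+h|\le|\lambda_k|+\Re(\overline hu_k)+|h|^2
\qquad(|\lambda_k|\ge\tfrac12,\ h\in\C).
\end{equation}

\begin{lem}\label{lem:balance}
Let \(a\le1/20\) and \(M=ma^2\). Then \(M\ge\log n-1\) and
\(\beta^2\ll(B+2)M\).
\end{lem}

\begin{proof}
For every \(k\),
\[
\log|\lambda_k-a|\le|\lambda_k|-1-a\Re u_k+a^2.
\]
If \(|\lambda_k|\ge1/2\), this follows from \eqref{eq:taylor}. If
\(r=|\lambda_k|<1/2\), it follows from
\[
\log(r+a)-r+1\le\log0.55+0.5<-a.
\]
Sum over \(k<n\), and use \eqref{eq:fermat} and \(|P'(a)|\ge n\). This
gives \(\log n\le1+M\).

Let \(N\) be the number of eigenvalues of \(A\) of modulus less than
\(1/2\). Put \(\varphi(r)=r\) for \(r\ge3/4\), and
\(\varphi(r)=\frac34+\frac34\log\frac{4r}3\) for \(r<3/4\). Then
\(\varphi(r)\le r\) for all \(r\), and \(\varphi(r)\le r-1/20\) for
\(r\le1/2\). Since \(|\zeta_j|\ge1-a>3/4\),
Lemma~\ref{lem:major}(ii) gives
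\[
n-L\le\sum_j|\zeta_j|\le n-\frac{N-1}{20}.
\]
Thus \(N\le20L+1\).

Put \(v_j=\zeta_j/|\zeta_j|\). For \(h\in\C\),
Lemma~\ref{lem:major}(i), \eqref{eq:fermat} and \eqref{eq:taylor} give
\[
n-L+\Re\Bigl(\overline h\sum_jv_j\Bigr)\le\sum_j|\zeta_j+h|
\le\sum_k|\lambda_k+h|\le n+n|h|^2+2N|h|.
\]
Optimizing in \(h\), we obtain \(|\sum_jv_j|\le2\sqrt{nL}+2N\).

Next, \(\Im q_j=\rho_j|q_j|\Im v_j\), so
\[
\Im v_j-\Im q_j=(1-|q_j|)\Im v_j+(\rho_j^{-1}-1)\Im q_j.
\]
Here \(|\rho_j^{-1}-1|\le2a\). Also \(\sum_j(1-|q_j|)\le H\le2L\), by
\eqref{eq:L} and \(\rho_j\ge1/2\). Using \eqref{eq:BD} and \(L\le n\), we
conclude that
\[
|\beta|=a\Bigl|\sum_j\Im q_j\Bigr|
\le a\bigl(2\sqrt{nL}+2N+2L+2\sqrt{2nD}\bigr)
\ll a\sqrt{n(L+D+1)}.
\]
Since \(L+D+1=B+2\), the lemma follows.
\end{proof}

\begin{prop}\label{prop:origin}
The sequence cannot satisfy \(a\to0\).
\end{prop}

\begin{proof}
Suppose that \(a\to0\). By Lemma~\ref{lem:balance}, \eqref{eq:BD} and
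\eqref{eq:ST},
\[
S\asymp M\to\infty,\qquad D\le M/2,\qquad T\asymp L+M.
\]
Thus the first three hypotheses of Lemma~\ref{lem:positive} hold.

By \eqref{eq:L}, \(2H+|d|\le4L\). Hence \eqref{eq:s} gives
\[
M-4aL-2\sqrt{MV}\le ma\Re s=B\le L+\frac M2.
\]
Therefore \(M\ll L+V\), and so \(T\ll L+V\). By \eqref{eq:decay},
\(|F|\ll e^{-cT}\) on \([\tau,1]\), which is the fourth hypothesis.
Since \(T\le1+2ma=o(n)\), Lemma~\ref{lem:positive} gives
\(\Re I\to\infty\) along a subsequence. This contradicts \eqref{eq:bad},
as \(K\Pi_0\le e\).
\end{proof}

\section{The argument in the bounded range}\label{sec:bounded}

Throughout this section, \(a\to a_*\in(0,\infty)\). We first show that
the sequence must approach the extremal configuration.

\begin{lem}\label{lem:approach}
Along a subsequence, \(K\gg1\), \(\Pi\gg1\), \(r_1\ll1\), \(H\ll1-K\),
\(a\to1\), \(s\to1\) and \(\mu\to0\).
\end{lem}

\begin{proof}
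By \eqref{eq:ST} and \eqref{eq:BD}, we have \(S\asymp T\asymp n\) and
\(\beta^2\ll(B+2)T\).

Suppose that \(L\), \(V\) and \(\sum_j(\rho_j-1)^2\) are all \(o(n)\). By
\eqref{eq:L}, the indices with \(\rho_j\ge1/2\) contribute at most \(2L\)
to \(H\). There are \(o(n)\) other indices, and for them
\(|\zeta_j-a|=a/|x_j|<2a\). Hence \(H=o(n)\). Since \(|d|\le L\),
\eqref{eq:s} gives \(s\to a_*\), and so \(B/n\to a_*^2\). This is
impossible, because
\[
B\le L+S/2\le(a_*^2/2+o(1))n.
\]

Thus, along a subsequence, one of the three quantities is at least
\(cn\). By \eqref{eq:decay}, \(|F|\ll e^{-cn}\) on \([\tau,1]\). Now
Lemma~\ref{lem:positive} and \eqref{eq:bad} give \(K\Pi\gg1\). Both
factors are at most \(1\), so \(K\gg1\) and \(\Pi\gg1\). By
\eqref{eq:Pi}, \(V\ll1\), and hence \(r_1\ll1\). The numbers \(\zeta_j\)
and \(d\) are therefore bounded, and
\[
H\ll\sum_j\log|\zeta_j-a|=\log\frac1K\ll1-K.
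\]
By \eqref{eq:s}, \(\mu\to0\) and \(s\to a_*\). In particular \(a_*\le1\)
and \(b\sim a_*^2n\). Since \(|G-1/b|\le S/B^3\), Lemma~\ref{lem:gauss}
gives \(aI\to1/a_*\). But \(\Re(aI)\le K\Pi\le1\), so \(a_*=1\).
\end{proof}

For a circulant, the diagonal entry \(d\) is the mean of the eigenvalues.
For a general normal matrix it is a further parameter, and it can rotate
\(I\) away from the real axis. We control it through \(A^{-1}\).

\begin{prop}\label{prop:bounded}
The sequence cannot satisfy \(a\to a_*\in(0,\infty)\).
\end{prop}

\begin{proof}
Pass to the subsequence of Lemma~\ref{lem:approach}, and put
\[
\Delta=1-K\Pi+\nu,\qquad W=\E|\zeta|^2,\qquad Z=|\det A[l]|.
\]
Then \(H\ll\Delta\), and \(V\le2\log(1/\Pi)\ll\Delta\). Since the
\(\zeta_j\) are bounded, \(|\zeta_j-\zeta_{j'}|\ll|q_j-q_{j'}|\). Hence
\[
W\ll\nu+|\mu|^2\to0,\qquad Z\le W^{m/2}=o(W).
\]

From \(\Pi\le er_n\) we get \(r_n\gg1\). Therefore
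\[
\bigl|\overline d-(A^{-1})_{ll}\bigr|
=\Bigl|\sum_kp_{lk}\bigl(\overline{\lambda_k}-\lambda_k^{-1}\bigr)\Bigr|
\le\max_k|r_k-r_k^{-1}|\ll\sqrt V.
\]
As \(|(A^{-1})_{ll}|=Z/\Pi\), this gives \(|d|\ll Z+\sqrt\Delta\). By
\eqref{eq:s},
\[
|\mu|^2+|s-a|^2\ll\frac{\Delta+Z^2}n.
\]
Thus \(W\ll\Delta+o(W)\), and so \(W\ll\Delta\). If \(\Delta=0\), then
all the \(\zeta_j\) vanish and \(K=1\), whence \(a=1\). This has been
excluded, so \(\Delta>0\). We also have
\[
|F(1)|=KZ=o(\Delta),\qquad (\Im s)^2=o(\Delta).
\]

Apply Lemma~\ref{lem:identity} with \(\kappa=m-2-m\sqrt W\sim n\). Then
\(R=O(\nu/n)=o(\Delta)\), and
\[
\Re(aI)=\Re\frac1s+o(\Delta)=\frac1{|s|}+o(\Delta)
\ge1+\frac\nu2+o(\Delta).
\]
Hence \(\Re(aI)-K\Pi\ge\Delta/2+o(\Delta)>0\), contrary to
\eqref{eq:bad}.
\end{proof}

\section{The argument far from the origin}\label{sec:far}

When \(a\asymp n\), only boundedly many of the \(y_j\) matter, and the
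Gaussian comparison no longer applies. The following lemma replaces it.

\begin{lem}\label{lem:pd}
Let \(k\ge0\) and \(w_1,\dots,w_k\in\C\), with \(|w_j|<1\) and
\(\sum_j|w_j|\le1\). Then
\[
\Re\int_0^\infty e^{-v}\prod_{j=1}^k(1+w_jv)\dd v>0.
\]
\end{lem}

\begin{proof}
By removing or adding terms with \(w_j=0\), we may assume that \(k\ge2\)
and that there are numbers \(\ell_j>0\) with \(\ell_j\ge|w_j|\) and
\(\sum_j\ell_j=1\). For \(v\ge0\), put \(g_j(v)=(1+w_jv)e^{-\ell_jv}\)
and \(g_j(-v)=\overline{g_j(v)}\). The Fourier transform of \(g_j\) is
\[
\widehat g_j(\xi)
=2\Re\Bigl(\frac1{\ell_j+i\xi}+\frac{w_j}{(\ell_j+i\xi)^2}\Bigr)
\ge\frac{2(\ell_j-|w_j|)}{\ell_j^2+\xi^2}\ge0.
\]
It is a nonzero integrable rational function, and so it is positive
almost everywhere. Twice the real part in the statement equals
\[
\int_{\mathbb R}\prod_jg_j
=(2\pi)^{1-k}(\widehat g_1*\dots*\widehat g_k)(0),
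\]
which is positive because \(k\ge2\).
\end{proof}

\begin{prop}\label{prop:far}
The sequence cannot satisfy \(a\to\infty\).
\end{prop}

\begin{proof}
Suppose that \(a\to\infty\). By \eqref{eq:bad} and \eqref{eq:Pi}, it
suffices to show that \(\Re I\ge c\) along a subsequence. We first claim
that
\begin{equation}\label{eq:far}
T\asymp n,\qquad |F(t)|\le e^{1-cnt}\quad(\tau\le t\le1).
\end{equation}
If \(L\ge n/4\), this follows from \(L\le T\le4n\) and \eqref{eq:decay}.

Let \(L<n/4\), and let \(J=\{j:|\zeta_j-a|\le2\}\). By \eqref{eq:L},
\(\sum_{j\notin J}\rho_j\le L\), so \(\sum_{j\in J}\rho_j\ge n/2\). For
\(j\in J\) and \(a\ge8\),
\[
\rho_j\ge\frac a2-1\ge\frac{1+a}3\ge2.
\]
Hence, for \(t\ge\tau\) we have \(t\rho_j\ge1/300\), and
\[
\tau(\rho_j-1)^2\gg\rho_j,\qquad
\frac{t^2(\rho_j-1)^2}{1+t\rho_j}\gg t\rho_j.
\]
Summing over \(J\) and using \eqref{eq:BD} and \eqref{eq:decay} proves
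\eqref{eq:far}.

Suppose now that \(a=o(n)\). Then \(\tau T\to\infty\), and
\(\int_\tau^1|F|=o(1/n)\). Also \(S\gg n\) and \(\beta^2\le2n(B+1)\).
Lemma~\ref{lem:positive} gives \(\Re I\ge c\).

In the remaining case we may assume that \(a/n\to\alpha\in(0,1/2]\). At
most \(2n/a=O(1)\) indices satisfy \(|\zeta_j|\ge a/2\). The sum of
\(\rho_j\) over all other indices is at most \(2n/a\). Along a
subsequence, the former indices are \(1,\dots,k\) with \(k\) fixed, and
\(y_j/n\to w_j\) for \(j\le k\). Here \(\sum_j|w_j|\le1\) and
\(|w_j|\le\alpha\). For fixed \(v\ge0\),
\[
F(v/n)=\prod_j\Bigl(1-\frac vn+\frac{vy_j}n\Bigr)
\longrightarrow e^{-v}\prod_{j=1}^k(1+w_jv).
\]
Since \(n\tau=O(1)\), \eqref{eq:decay} and \eqref{eq:far} give
\(|F(v/n)|\ll e^{-cv}\) for \(0\le v\le n\). By dominated convergence and
Lemma~\ref{lem:pd}, \(\Re I\) tends to a positive limit.
\end{proof}

\section{An effective argument for the standard deviation}
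\label{sec:effective}

\begin{proof}[Proof of Theorem~\ref{thm:effective}]
Let \(n\ge10^4\), and suppose that the theorem fails. Then \(A\) is not
scalar, and we may assume that
\[
\sum_k\lambda_k=0,\qquad \sum_k|\lambda_k|^2=n,\qquad
a=\lambda_n\ge0,\qquad \varrho(A,a)>1.
\]
In particular, \(K<1\). We show that, for every \(l\), we have \(s\ne0\)
and
\begin{equation}\label{eq:goal}
\cos\phi-|(1-as)F(1)|-|R|>|s|K\Pi,\qquad \phi=\arg s.
\end{equation}
By Lemma~\ref{lem:identity}, this gives \(\Re(aI)>K\Pi\) for every
\(l\), contrary to \eqref{eq:average}.

\smallskip
\emph{Step 1: moment estimates.} The bounds in this step adapt those of
Bouthat and Fallat~\cite[Section~2]{BF26} to the case \(d\ne0\). Since
\(\sum_{k<n}|a-\lambda_k|^2=n(1+a^2)\) and \(|P'(a)|\ge n\), the
inequality \(\log x\le x-1\) gives \(2\log n\le1+na^2\). The same
inequality bounds \(\Pi\). Thus
\[
M:=ma^2>17.4,\qquad \Pi\le ae^{(1-a^2)/2}\le1.
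\]
By Lemma~\ref{lem:major}(i), \(\mu=-d/m\) and
\(\sum_j|\zeta_j|^2+|d|^2\le n\). Hence
\[
0\le X:=\E|\zeta-a|^2-1\le a^2+\frac{1+a^2-(|d|-a)^2}m.
\]
It follows that \(\sqrt X\le1.03a\) and \(|d|\le a+\sqrt{1+na^2}\), so
that \(|\mu|\le0.0105a\). Define \(\delta\ge0\) by
\(\delta^2=1-\E|q|^2\). By Cauchy--Schwarz,
\[
|a-\mu-\overline s|\le\E\frac{1-|q|^2}{|q|}\le\delta\sqrt X,
\qquad
\E\rho\le\sqrt{\E|\zeta|^2\,\E|q|^2}.
\]
Therefore
\begin{equation}\label{eq:two}
|s-a|\le|\mu|+1.03a\delta\le(0.0105+1.03\delta)a,\qquad
|1-as|\le\E\rho\le1.0001\sqrt{1-\delta^2}.
\end{equation}
Use the first bound if \(\delta\le0.7\) and the second otherwise. In
both cases \(s\ne0\) and \(\cos\phi\ge0.68\). We also note that
\(|F(1)|\le(\E\rho)^m\) and \(K\le(1-\delta^2)^{m/2}\).

\smallskip
\emph{Step 2: \(\delta\ge1/5\).} Here \(\E\rho\le0.98\), so
Lemma~\ref{lem:identity} applies with \(\kappa=0.0197m\). Since
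\(ma^2\nu\le\sum_j\rho_j^2\le n\), we get \(|R|\le0.26\). Both \(|F(1)|\)
and \(K\) are less than \(10^{-80}\), and \eqref{eq:goal} follows.

\smallskip
\emph{Step 3: \(\delta<1/5\) and \(a\le1/3\).} Whenever \(\delta<1/5\),
\eqref{eq:two} gives
\[
\E\rho^2=1-2a\Re s+a^2(1-\delta^2)
\le1-a^2(0.979-2.06\delta+\delta^2)\le1-0.6a^2.
\]
Hence \(a^2\le5/3\) and \(\E\rho\le1-0.3a^2\). Since \(1-\rho_j\le a\),
we may take \(\kappa=0.3M-2a\ge0.295M\). This gives
\begin{equation}\label{eq:R}
|R|\le\frac{11.5\,\nu}M.
\end{equation}
If also \(a\le1/3\), then
\[
\cos\phi\ge0.976,\quad |R|\le0.661,\quad
|F(1)|\le e^{-0.3M}\le0.006,\quad
|s|\Pi\le1.22\sqrt e\,a^2\le0.225.
\]
Again \eqref{eq:goal} follows.

\smallskip
\emph{Step 4: \(\delta<1/5\) and \(a>1/3\).} Put
\(\Delta=1-|s|K\Pi>0\). Then
\[
\nu\le2\Delta,\qquad \Delta\ge1-(1-\delta^2)^{10}\ge8\delta^2.
\]
Since \(M\ge1111\), \eqref{eq:R} gives \(|R|\le0.021\Delta\).

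Let \(t=d/\max\{1,|d|\}\), and let \(A'\) be obtained from \(A\) by
subtracting \(t\) from the entry \((l,l)\). The squared Frobenius norm of
\(A'\) is at most \(n-|t|^2\), so
\[
|\det A'|\le e^{-|t|^2/2}\le1-|t|^2/3.
\]
As \(\det A=\det A'+t\det A[l]\), we obtain
\(|t|^2\le3(1-\Pi+|\det A[l]|)\). Multiply by \(K\) and add
\((1-K)|t|^2\le3(1-K)\). Since \(K|\det A[l]|=|F(1)|\), the result is
\(|t|^2\le3(\Delta+|F(1)|)\). Now \(|d|^2\le n|t|^2\), so
\begin{equation}\label{eq:mu}
|\mu|^2\le0.00031\,(\Delta+|F(1)|).
\end{equation}

Next, \(1-as=-\mu s-\E[\zeta(q-s)]\). Hence
\[
\E\rho^2=|1-as|^2+a^2\nu\le2|\mu|^2+4\nu,
\]
and
\[
|F(1)|\le(\E\rho)^{m-2}\,\E\rho^2\le e^{-300}(2|\mu|^2+8\Delta).
\]
Together with \eqref{eq:mu}, this gives \(|F(1)|\le0.01\Delta\) and
\(|\mu|^2\le0.0004\Delta\). By \eqref{eq:two},
\[
1-\cos\phi\le\sin^2\phi\le(3|\mu|+1.03\delta)^2
\le18|\mu|^2+2.2\delta^2\le0.29\Delta.
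\]
The left side of \eqref{eq:goal} is therefore at least \(1-0.33\Delta\),
while the right side equals \(1-\Delta\).

The last assertion of the theorem follows from
\(\sigma_2(A)\le\|A\|\).
\end{proof}

\section{Assembly of the ranges}\label{sec:assembly}

\begin{proof}[Proof of Proposition~\ref{prop:row}]
A sequence of counterexamples has a subsequence along which \(a\)
converges in \([0,\infty]\). Propositions~\ref{prop:origin},
\ref{prop:bounded} and~\ref{prop:far} exclude every possible limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the matrix \(A_0\) in (i), \eqref{eq:cramer} gives \(Q_l=z^{n-1}\)
for all \(l\), so \(\varrho(A_0,1)=1=\sigma_1(A_0)\). For the matrix in
(ii), each \(A_0[l]\) has spectrum \(\{0,1-1/n\}\), so
\(\varrho(A_0,1)=1/n=\sigma_1(A_0)\). Thus both families give equality.
Scalar matrices are included, with \(c=\lambda\).

It remains to show that a nonscalar normal matrix with
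\(\varrho(A,\lambda)\ge\sigma_1(A)\) belongs to one of the two families.
After an affine change, \eqref{eq:H} and \eqref{eq:norm} hold with
\(a=\lambda\).

Suppose that \(a\le n/2+1\). By Proposition~\ref{prop:row}, each \(l\)
satisfies one of the following alternatives:
\[
\Re I_l>K_l\Pi_0,\qquad\text{or}\qquad a=1\ \text{ and }\ Q_l=z^{n-1}.
\]
In the second alternative, \(I_l=K_l=1\ge\Pi_0\). So every term of the
sum in \eqref{eq:average} is at least \(\Pi_0\), and the first
alternative never occurs. Hence \(P'=nz^{n-1}\) and \(P=z^n-1\).
Comparing residues in \eqref{eq:cramer} gives \(p_{lk}=1/n\) for all
\(l\) and \(k\). This is family (i).

Suppose that \(a>n/2+1\). Then \(|\lambda_k-a|>2\) for \(k<n\). The
numbers \(c_l=\sum_kp_{lk}|\lambda_k|\) have mean \(1\). Take any \(l\)
with \(c_l\le1\), and consider
\[
\frac{zQ_l(z)}{P(z)}=1+\sum_k\frac{p_{lk}\lambda_k}{z-\lambda_k}.
\]
For small \(\eta>0\), the sum has modulus less than \(1\) on the circle
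\(|z-a|=1+\eta\). The function has a pole at \(a\), so by the argument
principle it has a zero inside the circle. Letting \(\eta\to0\), we find
a zero \(\zeta\) with \(|\zeta-a|\le1\). Since \(\zeta\ne0\), it is a
zero of \(Q_l\), and \eqref{eq:H} gives \(|\zeta-a|=1\). Therefore
\[
1\le\sum_k\frac{p_{lk}|\lambda_k|}{|\zeta-\lambda_k|}\le c_l\le1.
\]
As \(|\zeta-\lambda_k|>1\) for \(k<n\), it follows that
\[
c_l=p_{ln}a=1,\qquad p_{lk}\lambda_k=0\quad(k<n).
\]
In particular, no \(c_l\) is less than \(1\). Hence all of them equal
\(1\), and these relations hold for every \(l\). Summing over \(l\) gives
\(a=n\) and \(\lambda_k=0\) for \(k<n\), and then \(p_{ln}=1/n\) for all
\(l\). This is family (ii).
\end{proof}

\appendix

\section{Numerical audit}\label{app}

The table lists the numerical inequalities used in
Section~\ref{sec:effective}, where \(n\ge10^4\) and \(m=n-1\). Each
expression involving \(n\) is monotone, so it suffices to evaluate it at
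\(n=10^4\).

\begin{center}
\small
\begin{tabular}{@{}lll@{}}
\toprule
Quantity & Bound & Use\\
\midrule
\((m/n)(2\log n-1)\) & \(>17.4\) & lower bound for \(M\)\\
\((1+1/17.4+1/m)^{1/2}\) & \(<1.03\) & \(\sqrt X\le1.03a\)\\
\((1+1.03\sqrt n)/m\) & \(<0.0105\) & \(|\mu|\le0.0105a\)\\
\((1-0.7315^2)^{1/2}\) & \(>0.68\) & \(\cos\phi\) in Step 1\\
\(n/(0.0197m)^2\) & \(<0.26\) & \(|R|\) in Step 2\\
\(2/\sqrt{17.4\,m}\) & \(<0.005\) & \(\kappa\ge0.295M\)\\
\((1-0.2165^2)^{1/2}\) & \(>0.976\) & \(\cos\phi\) in Step 3\\
\(1-0.96^{10}\) & \(>0.32\) & \(\Delta\ge8\delta^2\), by concavity\\
\(3n/m^2\) & \(<0.00031\) & \eqref{eq:mu}\\
\(0.3(m-2)/9\) & \(>300\) & \(|F(1)|\) in Step 4\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
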